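\documentclass[conference,onecolumn]{IEEEtran}
\usepackage{cite}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\ip}[2]{\langle #1|#2\rangle}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\coh}{\operatorname{coh}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\MPPS}{\mathit{MPPS}_{hit}}

\begin{document}

\title{Quantum ensemble of classifiers trained with a fourth-root number of data queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A quantum ensemble holds $M$ classifiers in superposition. Araujo and da Silva observed in simulations that it classifies much better when a training step is added. In this work, we determine how many accesses to the data training requires. We give a procedure that comes within $\eps$ of the best accuracy in the ensemble with $O(M^{1/4}\eps^{-1}\log^7M)$ queries to the circuit that prepares the data and to its inverse. The best earlier bound linear in $1/\eps$ was $O(\sqrt M/\eps)$. We also prove a lower bound, which shows that the optimal number of queries is $\min\{M^{1/4}/\eps,\,1/\eps^2\}$ up to logarithmic factors. The results cover both classical and quantum classifiers, and they do not depend on the dimension of the data.
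\end{abstract}

\section{Introduction}

Machine learning uses data to choose, among many candidate models, those that predict well. A quantum computer can place both the data and the candidates in superposition. A basic question of quantum machine learning is how much this reduces the cost of making the choice.

Schuld and Petruccione~\cite{SP} proposed a quantum ensemble in which each classifier is weighted by its accuracy and nothing is optimized. That ensemble was later dequantized~\cite{ASP}. Araujo and da Silva~\cite{AS} added a training step. On three benchmark datasets, it raised the mean probability of a correct answer from between $0.35$ and $0.55$ to as much as $0.98$. Their evidence is numerical, and it gives no guarantee on accuracy or on the necessary cost of training. Other constructions of quantum ensembles appear in~\cite{Mac,Tol}.

Guarantees are available from general algorithms. Amplitude estimation combined with minimum finding~\cite{BHMT,DH} selects an $\eps$-optimal classifier among $M$ with about $\sqrt M/\eps$ queries~\cite{WYLC}, and Bae~\cite{Bae} recently obtained $O(\sqrt M/\eps)$ with no logarithmic factor. This is optimal when a query reveals the performance of one classifier~\cite{WYLC,BKS}. In an ensemble, however, all classifiers see the same example once it has been loaded, so that lower bound does not apply to data accesses. Learning from a data-preparation circuit and its inverse is understood when some classifier is perfect~\cite{SSG}. The general, or agnostic, case is listed as open in~\cite{Cha,IYM}.

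In this work, we settle the agnostic case in terms of the number of classifiers, up to logarithmic factors. The dependence on $M$ turns out to be $M^{1/4}$. The resulting ensemble is within $\eps$ of the best possible weighting of its members, on every dataset, in the main metric of~\cite{AS}. We count data queries only and make no claim about the number of other gates.

Section~\ref{sec:qc} describes the query model and the tools we use. Section~\ref{sec:ens} describes quantum ensembles and the training problem. Section~\ref{sec:main} presents the training procedure and proves both bounds. Section~\ref{sec:concl} discusses limitations and open questions.

\section{Quantum computing}
\label{sec:qc}

The input is an unknown unitary $U$ on a finite-dimensional space, and we write $u=U\ket0$. A \emph{query} is an application of $U$ or $U^\dagger$, possibly controlled. Operations that do not depend on $U$ are free. A prime marks a quantity that belongs to a second oracle $U'$, and throughout
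\[
d=u'-u .
\]

We design algorithms for a finite set $\mathcal U$ of oracles, with a query bound $T$ that does not depend on $\mathcal U$. Taking $\mathcal U$ to be a $1/(100T)$-net in operator norm extends such an algorithm to all oracles and lowers its success probability by at most $0.02$. We may write vectors in infinite-dimensional spaces, since finitely many vectors span a finite-dimensional one.

The \emph{coherent state} of a vector $v$ is the unit vector $\coh(v)=e^{-\|v\|^2/2}\bigoplus_{n\ge0}v^{\otimes n}/\sqrt{n!}$. It satisfies
\begin{equation}
\ip{\coh(v)}{\coh(v')}=\exp\!\big(\ip{v}{v'}-\tfrac12\|v\|^2-\tfrac12\|v'\|^2\big).
\label{eq:coh}
\end{equation}

We prepare states with the adversary method for unitary oracles~\cite{Bel,BY}. Let $O_U=\ket1\bra0\otimes U+\ket0\bra1\otimes U^\dagger$, tensored with the identity on any auxiliary space. This is a Hermitian unitary that takes two queries. We say that a matrix $G$ indexed by $\mathcal U$ \emph{has cost} $(C_U)_{U\in\mathcal U}$ if there are vectors $x_U,y_U$ with
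\[
G(U,U')=\bra{x_U}(O_U-O_{U'})\ket{y_{U'}},\qquad
\tfrac12\big(\|x_U\|^2+\|y_U\|^2\big)\le C_U .
\]
The adjoint $G^\dagger$ then has the same cost. Multiplying $G$ by a scalar multiplies the cost by its modulus. Costs add under sums and integrals of matrices, by taking direct sums and direct integrals of the vectors. Since $(O_U-O_{U'})\ket0\ket0=-\ket1\otimes d$, for every $\alpha>0$ each of the matrices
\begin{equation}
\ip{x_U}{d\otimes y_{U'}}\quad\text{and}\quad\ip{d\otimes y_U}{x_{U'}}
\qquad\text{has cost}\qquad
\tfrac12\big(\alpha^{-1}\|x_U\|^2+\alpha\|y_U\|^2\big).
\label{eq:basic}
\end{equation}

The next lemma is a form of the algorithm of Belovs and Yolcu~\cite{BY}. We include its proof because we need the error for each oracle separately.

\begin{lemma}
\label{lem:adv}
Let $(\psi_U)$ be unit vectors such that the matrix $1-\ip{\psi_U}{\psi_{U'}}$ has cost $(C_U)$. For every integer $T\ge1$, there is an algorithm with $2T$ queries whose final state on oracle $U$ is within distance $2\sqrt{C_U/T}$ of $\psi_U$ tensored with a fixed state.
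\end{lemma}

\begin{proof}
Call the matrix $G$ and put $K=I-O_UO_{U'}$. Then $G(U,U')=\bra{O_Ux_U}K\ket{y_{U'}}$. As $G$ is Hermitian, also $G(U,U')=\bra{y_U}K\ket{O_{U'}x_{U'}}$. With $p_U^\pm=O_Ux_U\pm y_U$, this gives
\[
4G(U,U')=\bra{p_U^+}K\ket{p_{U'}^+}-\bra{p_U^-}K\ket{p_{U'}^-}.
\]
Hence $v_U=\frac12(p_U^+\oplus O_Up_U^-)$ satisfies $\|v_U\|^2\le C_U$ and
\[
1+\ip{O_Uv_U}{O_{U'}v_{U'}}=\ip{\psi_U}{\psi_{U'}}+\ip{v_U}{v_{U'}} .
\]
So a single unitary maps $\ket0\oplus O_Uv_U$ to $\psi_U\oplus v_U$ for all $U$.

Start from $T^{-1/2}(\ket0\oplus\dots\oplus\ket0\oplus v_U)$, with $T$ copies of $\ket0$. In step $i$, apply $O_U$ to the last summand, and then that unitary to the $i$th and last summands. The result is $T^{-1/2}(\psi_U\oplus\dots\oplus\psi_U\oplus v_U)$. The algorithm performs the same steps with $0$ in place of $v_U$. Removing $v_U$ at the start and at the end causes an error of at most $2\|v_U\|/\sqrt T$.
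\end{proof}

\section{Quantum Ensembles}
\label{sec:ens}

Let $E$ be a set of $M\ge2$ classifiers. Each $\theta\in E$ is described by a known operator $0\preceq h_\theta\preceq I$. Its accuracy is
\[
a_\theta=\bra u h_\theta\ket u,\qquad\text{and we put}\quad a^*=\max_{\theta\in E} a_\theta .
\]
For a classical dataset, $u=N^{-1/2}\sum_{j=1}^N\ket{j,x_j,y_j}$, and $h_\theta$ projects onto the examples with $f(x,\theta)=y$. The set $E$ may be a grid of neural network weights, or a list of networks produced by gradient descent as in~\cite{AS}. The circuit $U$ may also sample from the underlying population, with arbitrary auxiliary registers, in which case $a_\theta$ is the true accuracy. For quantum classifiers acting on quantum data, the $h_\theta$ need not commute.

\subsection{The ensemble state and its accuracy}

A quantum ensemble with weights $w$ is a state $\sum_\theta\sqrt{w_\theta}\ket\theta\ket{\mathrm{aux}_\theta}$. It labels an input by running the classifier named in the first register and measuring the answer, so the auxiliary unit vectors do not affect its predictions. The mean probability per sample of a correct answer, which is the main metric of~\cite{AS}, is
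\[
\MPPS=\sum_\theta w_\theta a_\theta\le a^*
\]
on the data described by $U$.

The untrained ensemble of~\cite{SP} has $w_\theta\propto a_\theta$, so its $\MPPS$ is $\sum a_\theta^2/\sum a_\theta$. If one classifier is perfect and the others have accuracy $1/2$, this is only $1/2+1/(M+1)$.

\subsection{The training problem and earlier bounds}

We call $\theta$ \emph{$\eps$-optimal} if $a_\theta\ge a^*-\eps$. The \emph{training problem} is to output an $\eps$-optimal classifier with probability at least $2/3$.

Two upper bounds were known. The first is $O(\sqrt M/\eps)$~\cite{Bae}. Up to logarithms, that many queries even estimate all $M$ accuracies, and at high precision they are necessary for that task~\cite{Hug,CHJ}. The second bound uses only copies of $u$. For classical data, $O(\eps^{-2}\log M)$ copies suffice by Hoeffding's inequality. For general $h_\theta$, shadow tomography estimates every $a_\theta$ within $\eps$, with any constant confidence, from $O(\eps^{-2}\log^2M)$ copies~\cite{GPSTW}. Without $U^\dagger$, the factor $\eps^{-2}$ cannot be improved in the worst case~\cite{IYM}.

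\section{Quantum ensemble trained with few data queries}
\label{sec:main}

\begin{theorem}
\label{thm:up}
For all $M\ge2$, $0<\eps<1$ and operators $0\preceq h_\theta\preceq I$, the training problem can be solved with $O(M^{1/4}\eps^{-1}\log^7M)$ queries.
\end{theorem}

\begin{theorem}
\label{thm:low}
For all $M\ge2$ and $0<\eps\le1/12$, there are $M$ classical binary classifiers for which the training problem on classical datasets requires
\[
\Omega\Big(\min\Big\{\frac{M^{1/4}}{\eps},\ \frac1{\eps^2\log(1/\eps)}\Big\}\Big)
\]
queries. This holds even if a query may read $(x_j,y_j)$ for any superposition of indices $j$.
\end{theorem}

\begin{corollary}
\label{cor}
Let $\eps\le1/36$. Up to factors polylogarithmic in $M$ and $1/\eps$, the worst-case number of queries needed to prepare an ensemble with $\MPPS\ge a^*-\eps$ is $\min\{M^{1/4}/\eps,\,1/\eps^2\}$.
\end{corollary}

\begin{proof}
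Solve the training problem $O(\log(1/\eps))$ times with precision $\eps/4$, using Theorem~\ref{thm:up} or copies of $u$, whichever is cheaper. Estimate the accuracy of each output within $\eps/8$ and keep the best. An estimate with failure probability $\delta$ takes $O(\eps^{-1}\log(1/\delta))$ queries~\cite{BHMT}. We obtain an $\eps/2$-optimal classifier except with probability $\eps/2$. Deferring all measurements gives the ensemble.

Conversely, by Markov's inequality, measuring such an ensemble gives a $3\eps$-optimal classifier with probability at least $2/3$. So Theorem~\ref{thm:low} applies.
\end{proof}

The idea behind Theorem~\ref{thm:up} is as follows. Each classifier receives a \emph{level} $m_\theta\in[0,\beta]$, with $\beta\approx\eps^{-1}\log M$, and at most about a fraction $\lambda$ of the levels are nonzero. Next to the levels we keep a coherent state of examples reweighted by $\sum_\theta m_\theta h_\theta$. Its normalization supplies the weight $\exp(\sum_\theta m_\theta a_\theta)$, although no accuracy is ever estimated. Once its mean is subtracted, the reweighting costs about $\beta\sqrt{\lambda M}$ queries. Moving a good classifier from level $0$ to level $\beta$ costs about $\beta/\sqrt\lambda$. The two costs add, much as setup and search costs do in Ambainis's quantum walk~\cite{Amb}, and they balance at $\lambda=M^{-1/2}$.

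We bound the cost by the kinetic energy of a path of distributions. This quantity comes from optimal transport~\cite{BB} and has been used to analyze classical annealing~\cite{GTC}. Algorithms of the kind in Lemma~\ref{lem:adv} have been applied to quantum annealing in~\cite{CAG}.

Algorithm~\ref{alg} gives the procedure. A classifier is called \emph{raised} if $m_\theta=\beta$, and the state $\psi_t$ is defined in Eq.~\eqref{eq:state}.

\begin{algorithm}[ht]
\caption{Training the ensemble}
\label{alg}
\begin{algorithmic}[1]
\Procedure{Sample}{$\beta,b$}
  \State $J\gets\lceil\log_2(400\sqrt M)\rceil$, \ $m\gets0$
  \For{$\tau=2^{-J},2^{-J+1},\dots,1/2$}
    \State $\phi\gets m/\tau$
    \State Prepare $\psi_{2\tau}$ for this $\phi$ by Lemma~\ref{lem:adv}, and measure the levels $m$
  \EndFor
  \State \Return $m$
\EndProcedure
\Procedure{Train}{$\eps$}
  \State $b\gets1+\ln M$, \ $j^*\gets\lceil\log_2(\eps^{-1}\ln(1000M))\rceil$
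  \For{$j=0,\dots,j^*$}
    \State $\beta\gets2^j$
    \While{the estimated probability that \Call{Sample}{$\beta,b$} raises a classifier is below $0.07$}
      \State $b\gets b-1/\beta$
    \EndWhile
  \EndFor
  \State Call \Call{Sample}{$\beta,b$} up to $100$ times and \Return the first raised classifier
\EndProcedure
\end{algorithmic}
\end{algorithm}

\subsection{Assigning levels to the classifiers}

Fix $\beta>0$ and a threshold $b\in\mathbb R$. Put
\[
\lambda=M^{-1/2},\qquad \Lambda=\beta M^{1/4},\qquad g_\theta=a_\theta-b,\qquad e_\theta=e^{\beta g_\theta},\qquad Z=\sum_\theta e_\theta .
\]
In this subsection and the next, $\mathcal U$ is restricted to oracles with $Z\le1$. In particular, $g_\theta\le0$.

For $0\le t\le1$, let $\mu_t=\delta_0+t\big(\frac\lambda\beta\,ds+\delta_\beta\big)$. This is a measure on $[0,\beta]$ that does not depend on $U$. Define
\[
T_\theta(s)=e_\theta+\frac\lambda\beta\int_s^\beta e^{rg_\theta}\,dr,\qquad z_\theta=T_\theta(0),\qquad c_\theta=\int_0^\beta T_\theta(s)\,ds\le\beta z_\theta .
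\]
Let $\nu_t$ be the law of $m=(m_\theta)_{\theta\in E}$ whose coordinates are independent with laws $e^{sg_\theta}\mu_t(ds)/(1+tz_\theta)$. Since $z_\theta\le e_\theta+\lambda$,
\begin{equation}
\sum_\theta z_\theta\le2\sqrt M,\qquad \sum_\theta z_\theta^2\le4 .
\label{eq:z}
\end{equation}

Define the velocity
\[
V_\theta(s)=\frac{\beta\,T_\theta(s)\,e^{-sg_\theta}}{t\lambda(1+tz_\theta)}\quad(0<s<\beta),\qquad V_\theta(0)=V_\theta(\beta)=0 .
\]
For $0<s<\beta$ we have $\Pr[m_\theta>s]=tT_\theta(s)/(1+tz_\theta)$. Its derivative in $t$ is $T_\theta(s)/(1+tz_\theta)^2$, which equals $V_\theta(s)$ times the density of $m_\theta$ at $s$. Apply the identity $\E F(m_\theta)=F(0)+\int_0^\beta \partial_sF(s)\Pr[m_\theta>s]\,ds$ in each coordinate and use the product rule. For smooth $F$ and $t>0$, this gives
\begin{equation}
\frac{d}{dt}\,\E_{\nu_t}F(m)=\E_{\nu_t}\sum_\theta V_\theta(m_\theta)\,\partial_\theta F(m).
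\label{eq:transport}
\end{equation}

We center the levels with a known vector $\phi\in\mathbb R^M$. Put $k=\lceil\log_2M\rceil+2$ and $R=32k\Lambda$, and define
\begin{gather*}
\xi_\theta=m_\theta-t\phi_\theta,\qquad \zeta_\theta=V_\theta(m_\theta)-\phi_\theta,\qquad X=\sum_\theta\xi_\theta h_\theta,\\
Q=R\,(X/R)^{2k},\qquad A=RI+X+Q,\qquad
Q_\theta=\frac{\partial Q}{\partial\xi_\theta}=\sum_{i=0}^{2k-1}(X/R)^i\,h_\theta\,(X/R)^{2k-1-i}.
\end{gather*}
We have $A\succeq0$, because $1+x+x^{2k}\ge0$ for all real $x$. This is the only purpose of $Q$. For given $m$, $t$ and $\phi$, the Hermitian operators $X$, $Q$, $A$ and $Q_\theta$ do not depend on $U$.

The next lemma shows that a sample from an earlier time is a good enough center.

\begin{lemma}
\label{lem:mom}
Let $0<t\le2\tau\le1$. Let $m\sim\nu_t$ and $\tilde m\sim\nu_\tau$ be independent, and take $\phi=\tilde m/\tau$. Put $v=\sum_\theta\zeta_\theta(h_\theta+\frac12Q_\theta)u$. Then
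\[
\sum_\theta\E\zeta_\theta^2\le\frac{8\Lambda^2}t,\qquad
\E\|Q_\theta u\|^2\le\frac t{M^3}\ \text{ for each }\theta,\qquad
\E\|v\|^2\le\frac{100\Lambda^2}t .
\]
\end{lemma}

\begin{proof}
\emph{Velocities.} We have $T_\theta(s)\le e_\theta+\lambda e^{sg_\theta}$ and $e_\theta\le e^{sg_\theta}\le1$. Hence $0\le V_\theta\le2\beta\sqrt M/t$, and
\[
\E V_\theta^2\le\frac{\beta}{t\lambda}\int_0^\beta T_\theta(s)^2e^{-sg_\theta}\,ds\le\frac{2\beta^2}{t\lambda}(e_\theta+\lambda^2).
\]
The sum of these bounds is at most $4\Lambda^2/t$. Also $0\le\phi_\theta\le2\beta/t$ and $\E\phi_\theta^2\le\beta^2z_\theta/\tau\le2\beta^2z_\theta/t$. As $V_\theta$ and $\phi_\theta$ are nonnegative, $\zeta_\theta^2\le V_\theta^2+\phi_\theta^2$, and the first claim follows from Eq.~\eqref{eq:z}. We also get $|\zeta_\theta|\le2\beta\sqrt M/t$.

Next, $\E\zeta_\theta=c_\theta[(1+tz_\theta)^{-2}-(1+\tau z_\theta)^{-1}]$. Both terms in the bracket lie in $[1-2z_\theta,1]$, so $\sum_\theta|\E\zeta_\theta|\le2\beta\sum_\theta z_\theta^2\le8\beta$. The $\zeta_\theta$ are independent, and therefore
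\begin{equation}
\E\Big\|\sum_\theta\zeta_\theta h_\theta u\Big\|^2\le\sum_\theta\E\zeta_\theta^2+\Big(\sum_\theta|\E\zeta_\theta|\Big)^2\le\frac{72\Lambda^2}t .
\label{eq:mainterm}
\end{equation}

\emph{Levels.} The $\xi_\theta$ are independent, with $|\xi_\theta|\le2\beta$ and
\[
|\E\xi_\theta|=tc_\theta\Big|\frac1{1+tz_\theta}-\frac1{1+\tau z_\theta}\Big|\le\frac{t\beta z_\theta^2}2,\qquad
\E\xi_\theta^2\le\E m_\theta^2+t^2\,\E\phi_\theta^2\le3t\beta^2z_\theta .
\]
Let $N_p=\sum_{\theta_1,\dots,\theta_p}|\E\,\xi_{\theta_1}\cdots\xi_{\theta_p}|$, with $N_0=1$. Take $s=1/(4\Lambda)$, so that $s|\xi_\theta|\le1/2$. By independence and Eq.~\eqref{eq:z},
\[
\sum_{p\ge0}\frac{N_ps^p}{p!}
=\prod_\theta\sum_{i\ge0}\frac{|\E\xi_\theta^i|\,s^i}{i!}
\le\prod_\theta\big(1+s|\E\xi_\theta|+s^2\E\xi_\theta^2\big)
\le e^{2\beta ts+6\Lambda^2ts^2}\le e^t\le1+2t .
\]
Thus $N_p\le2t\,p!\,(4\Lambda)^p$ for $p\ge1$.

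The operator $Q_\theta^2$ is a sum of $4k^2$ products. Each has $p=4k-2$ factors $X/R$ and two factors $h_\theta$. Expand every $X$, and note that any product of the operators $h$ has norm at most $1$. This gives
\[
\E\|Q_\theta u\|^2\le\frac{4k^2N_p}{R^p}\le\frac{8k^2t\,p!}{(8k)^p}\le32k^2\,16^{-k}t\le64\cdot8^{-k}t\le\frac t{M^3}.
\]
Finally, $\E\|\sum_\theta\zeta_\theta Q_\theta u\|^2\le(4\beta^2M/t^2)\,M^2\,(t/M^3)\le4\Lambda^2/t$. Together with Eq.~\eqref{eq:mainterm}, this yields $\E\|v\|^2\le(\sqrt{72}+1)^2\Lambda^2/t\le100\Lambda^2/t$.
\end{proof}

\subsection{Preparing the levels in superposition}

Let $p_t$ be the density of $\nu_t$ with respect to $\mu=\mu_1^{\otimes M}$. Define the unit vector $\psi_t$, a vector-valued function in $L^2(\mu)$, by
\begin{equation}
\psi_t(m)=\sqrt{p_t(m)}\ \coh\big(A^{1/2}u\big).
\label{eq:state}
\end{equation}
Measuring $m$ in this state gives the law $\nu_t$, whatever $\phi$ is. The following lemma is the central step.

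\begin{lemma}
\label{lem:path}
Fix $\phi$ and $0<t_1\le1$, and put $\alpha_t=\Lambda/\sqrt t$. With $v$ given by the formula in Lemma~\ref{lem:mom}, the matrix $1-\ip{\psi_{t_1}}{\psi'_{t_1}}$ has cost
\begin{equation}
C_U(\phi)=R+\int_0^{t_1}\E_{m\sim\nu_t}\Big[\frac{\|v\|^2+\sum_\theta\zeta_\theta^2}{\alpha_t}+\alpha_t\Big(1+\sum_\theta\|Q_\theta u\|^2\Big)\Big]dt .
\label{eq:cost}
\end{equation}
\end{lemma}

\begin{proof}
For fixed $\phi$, the $Q_\theta$ are bounded and $\E\zeta_\theta^2=O(1/t)$, so the integral is finite. Write $G_t(U,U')=\ip{\psi_t}{\psi_t'}$.

At $t=0$ we have $m=0$ and $A=RI$, so $G_0=e^{R\ip ud}$ by Eq.~\eqref{eq:coh}. Hence
\[
G_0-1=\int_0^R\ip ud\,e^{r\ip ud}\,dr=\int_0^R\ip{u\otimes\coh(\sqrt r\,u)}{d\otimes\coh(\sqrt r\,u')}\,dr .
\]
This matrix has cost $R$ by Eq.~\eqref{eq:basic}. It remains to show that the derivative $\dot G_t$ has the integrand of Eq.~\eqref{eq:cost} as a cost.

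Put $n_t=\prod_\theta(1+tz_\theta)e^{-t\phi_\theta a_\theta}$. Since $\sum_\theta m_\theta a_\theta=\bra uX\ket u+t\sum_\theta\phi_\theta a_\theta$, we have
\[
p_t'(m)=p_t(m)\,\frac{n_t}{n_t'}\,\exp\big(\bra{u'}X\ket{u'}-\bra uX\ket u\big).
\]
Combine this with Eq.~\eqref{eq:coh}. The terms $\bra{u'}X\ket{u'}$ cancel, and we obtain
\begin{equation}
\ip{\psi_t(m)}{\psi_t'(m)}=\sqrt{n_t/n_t'}\;p_t(m)\,e^{\Phi},\qquad
\Phi=R\ip ud+\bra uX\ket d+\tfrac12\bra uQ\ket d-\tfrac12\bra dQ\ket{u'} .
\label{eq:overlap}
\end{equation}
So $G_t=\sqrt{n_t/n_t'}\;\E_{\nu_t}e^\Phi$, which is smooth in $t\in[0,1]$. Differentiating,
\[
\dot G_t=B+\frac12\Big(\frac{\dot n_t}{n_t}-\frac{\dot n_t'}{n_t'}\Big)G_t,
\qquad\text{where}\quad
B=\sqrt{n_t/n_t'}\;\frac d{dt}\E_{\nu_t}e^\Phi .
\]
As a matrix indexed by $(U,U')$, the second term is anti-Hermitian, while $\dot G_t$ is Hermitian. Therefore $\dot G_t=(B+B^\dagger)/2$, and any cost of $B$ is a cost of $\dot G_t$.

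The function $\Phi$ depends on $m$ and $t$ only through $\xi=m-t\phi$. By Eq.~\eqref{eq:transport},
\[
\frac d{dt}\E_{\nu_t}e^\Phi=\E_{\nu_t}\Big[e^\Phi\sum_\theta\zeta_\theta\frac{\partial\Phi}{\partial\xi_\theta}\Big]
=\E_{\nu_t}\Big[e^\Phi\Big(\ip vd-\frac12\sum_\theta\zeta_\theta\ip d{Q_\theta u'}\Big)\Big].
\]
Using Eq.~\eqref{eq:overlap} again,
\[
B=\int\ip{v\otimes\psi_t(m)}{d\otimes\psi_t'(m)}\,\mu(dm)
-\frac12\sum_\theta\int\ip{d\otimes\zeta_\theta\psi_t(m)}{Q_\theta u'\otimes\psi_t'(m)}\,\mu(dm).
\]
Apart from $d$, the left side of each inner product depends only on $U$, and the right side only on $U'$. Apply Eq.~\eqref{eq:basic} with $\alpha=\alpha_t$ to the first term and with $\alpha=1/\alpha_t$ to the second. Since $\|\psi_t(m)\|^2=p_t(m)$, the total is at most the integrand of Eq.~\eqref{eq:cost}.
\end{proof}

\begin{lemma}
\label{lem:sample}
\textsc{Sample}$(\beta,b)$ can be implemented with $O(\beta M^{1/4}\log^4M)$ queries so that, whenever $Z\le1$, its output is within total variation distance $0.01$ of $\nu_1$.
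\end{lemma}

\begin{proof}
For $\tau=2^{-J}$, Eq.~\eqref{eq:z} gives $\nu_\tau(m\ne0)\le2\sqrt M\tau\le1/200$. So the initial value $m=0$ is within distance $1/200$ of $\nu_\tau$.

Consider one iteration whose input has law exactly $\nu_\tau$. Take $t_1=2\tau$ in Lemma~\ref{lem:path}. By Lemma~\ref{lem:mom},
\[
\E_\phi\,C_U(\phi)\le R+\int_0^1\frac{110\Lambda}{\sqrt t}\,dt=R+220\Lambda .
\]
The algorithm knows $\phi$ and applies Lemma~\ref{lem:adv} to the corresponding states $\psi_{2\tau}$. By Jensen's inequality, the measured levels are within distance $2\sqrt{\E_\phi C_U(\phi)/T}$ of $\nu_{2\tau}$. This is at most $1/(200J)$ for some $T=O(RJ^2)$. The errors of the $J$ iterations add, and the total number of queries is $O(RJ^3)$.

Measurements with finitely many outcomes suffice. Each $C_U$ is continuous on the compact set $[0,\beta/\tau]^M$, and $\mathcal U$ is finite. So rounding $\phi$ to a fine enough grid raises every cost by at most $\Lambda$. From the last iteration we need only the set of raised classifiers.
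\end{proof}

\subsection{Training the ensemble}

Under $\nu_1$, the classifiers are raised independently, with probabilities $e_\theta/(1+z_\theta)\in[e_\theta/3,\,e_\theta]$. The linear weights $a_\theta$ of~\cite{SP} are thus replaced by weights of order $e^{\beta a_\theta}$. If $Z\le1$, the probability $P$ that some classifier is raised satisfies
\begin{equation}
Z/4\le1-e^{-Z/3}\le P\le Z .
\label{eq:P}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:up}]
Call one evaluation of the \textbf{while} condition a test, and put $\ell=\lceil\ln(400M)\rceil+1$. The algorithm returns an arbitrary classifier if some round $j$ needs more than $\ell$ tests, or if its last line finds no raised classifier.

A test in round $j$ calls \textsc{Sample} $O(\log\ell+j^*-j)$ times. By Hoeffding's inequality, this estimates the raising probability of \textsc{Sample} within $0.01$, except with probability $2^{j-j^*}/(40\ell)$. All tests are then accurate with probability at least $0.95$, and we assume that they are. By Lemma~\ref{lem:sample}, each estimate is within $0.02$ of $P$ as long as $Z\le1$.

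We show that $1/(400M)\le Z\le1$ throughout. Initially $1/e\le Z\le1$. There are two cases at each test.
\begin{itemize}
\item If the estimate is below $0.07$, then $Z\le4P<0.36<1/e$ by Eq.~\eqref{eq:P}. Lowering $b$ multiplies $Z$ by $e$, so $Z$ stays below $1$.
\item Otherwise $Z\ge P\ge0.05$, and the round ends. Doubling $\beta$ replaces $Z$ by $\sum_\theta e_\theta^2$, which lies in $[Z^2/M,Z^2]\subseteq[1/(400M),1]$.
\end{itemize}
It follows that no round needs more than $\ell$ tests.

After the last round, each call to \textsc{Sample} raises some classifier with probability at least $0.06$. A classifier that is not $\eps$-optimal has $e_\theta\le e^{-\beta\eps}\le1/(1000M)$, because $a^*\le b$. So a call raises such a classifier with probability at most $0.001+0.01$. The total failure probability is at most
\[
0.05+0.011/0.06+0.94^{100}<1/4,
\]
which leaves room for the loss of $0.02$ from Section~\ref{sec:qc}. Since $2^{j^*}=O(\eps^{-1}\log M)$, the number of queries is
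\[
\sum_{j=0}^{j^*}\ell\cdot O(\log\ell+j^*-j)\cdot O(2^jM^{1/4}\log^4M)=O(M^{1/4}\eps^{-1}\log^7M).\qedhere
\]
\end{proof}

\subsection{Showing that the fourth root is necessary}

We use Zhandry's compressed oracle~\cite{Zha}, in its form for product distributions~\cite{HM}, together with a hybrid argument~\cite{BBBV}. We compare a run on unbiased data with a run in which one classifier is better than the rest. The comparison uses a truncated likelihood ratio, and the error caused by the truncation produces the exponent $1/4$.

\begin{proof}[Proof of Theorem~\ref{thm:low}]
\emph{The instance.} Let $E=\{1,\dots,M\}$ and $f(x,\theta)=x_\theta$ for $x\in\{\pm1\}^M$. Fix any known labels $y_j\in\{\pm1\}$ and let $x_j=y_j\sigma_j$, with $\sigma_j\in\{\pm1\}^M$. Reading an example is then the same as reading $\sigma_j$, and one such read implements $U$ or $U^\dagger$.

Put $\gamma=4\eps\le1/3$. Let $D_0$ be uniform on $\{\pm1\}^M$, and let $D_\theta(\sigma)=2^{-M}(1+\gamma\sigma_\theta)$. Draw the $\sigma_j$ independently from $D_\theta$, with $N$ a large multiple of $\eps^{-2}\log M$. With probability at least $0.99$, all accuracies are within $\eps/4$ of their means, and then $\theta$ is the only $\eps$-optimal classifier. So a correct algorithm outputs $\theta$ with probability at least $0.66$.

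Suppose that it makes $T$ queries, and defer its measurements. Put $n=2T$ and assume, for a small absolute constant $c_0$, that
\begin{equation}
\gamma n\le c_0M^{1/4},\qquad \gamma^2n\ln(1/\gamma)\le c_0 .
\label{eq:few}
\end{equation}
We derive a contradiction. With no queries the output does not depend on $\theta$, so we may assume $n\ge1$. Then $\gamma^2\le\gamma^2n\le c_0$. We write $\avg$ for the average over $\theta\in E$.

\emph{The compressed oracle.} Give each example a cell with basis $\ket\bot$ (empty) and $\ket\sigma$ (filled). For $i\in\{0\}\cup E$, put
\[
\ket{d_i}=\ket\bot-\sum_\sigma\sqrt{D_i(\sigma)}\,\ket\sigma,\qquad F_i=I-\ket{d_i}\bra{d_i}.
\]
The reflection $F_i$ exchanges $\ket\bot$ with $\sum_\sigma\sqrt{D_i(\sigma)}\ket\sigma$. In \emph{run $i$}, all cells start empty. A query applies $F_i$ to the addressed cell, reads that cell coherently (doing nothing if it is empty), and applies $F_i$ again. Conjugating by $F_i^{\otimes N}$ shows that the output has the same law as on data drawn from $D_i$.

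A run contains $n$ reflections, and each fills at most one more cell. All its other steps are the same for every $i$, and they commute with every function of the cell contents.

On the addressed cell, let $Y_\theta\ket\sigma=\sigma_\theta\ket\sigma$ and $Y_\theta\ket\bot=0$. The vectors $\ket{\hat\theta}=-Y_\theta\ket{d_0}$ are orthonormal and orthogonal to $\ket{d_0}$. With $P_\theta=\ket{\hat\theta}\bra{\hat\theta}$, every state $\chi$ therefore satisfies
\begin{equation}
\avg\|P_\theta\chi\|^2\le1/M .
\label{eq:orth}
\end{equation}
Let $S_\theta$ be the sum of $\sigma_\theta$ over the filled cells. Put $r=1/(100\gamma)$, and let $\Pi_\theta$ project onto $|S_\theta|\ge2r$.

\emph{Step 1: large sums are rare.} We claim that every intermediate state $\chi$ of run $0$ satisfies
\begin{equation}
\avg\|\Pi_\theta\chi\|\le q:=100\gamma\,\big(2+4n/\sqrt M\big).
\label{eq:rare}
\end{equation}
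For contents with $l\le n$ filled cells, let $\Gamma_\theta=\E\,(|S_\theta+B_{n-l}|-r)_+^2$, where $B_i$ is a sum of $i$ independent uniform signs. Put $\omega=1+\avg\bra\chi\Gamma_\theta\ket\chi$. By Jensen's inequality $\Gamma_\theta\succeq r^2\Pi_\theta$, so it suffices to show $\sqrt\omega\le2+4n/\sqrt M$.

Initially, Hoeffding's inequality and Eq.~\eqref{eq:few} give, for small $c_0$,
\[
\omega-1\le\int_0^\infty4s\,e^{-(r+s)^2/(2n)}ds\le4n\,e^{-r^2/(2n)}\le4n\gamma^2\le1 .
\]

Only reflections change $\omega$. Fix the address and the contents of the other cells, of which at most $n-1$ are filled. Let $\Gamma_\pm$ be the value of $\Gamma_\theta$ when the addressed cell has $\sigma_\theta=\pm1$. Its value when that cell is empty is $(\Gamma_++\Gamma_-)/2$. Hence
\[
\Gamma_\theta=\tfrac12(\Gamma_++\Gamma_-)I+\Delta Y_\theta,\qquad\Delta=\tfrac12(\Gamma_+-\Gamma_-).
\]
Minkowski's inequality gives $|\sqrt{\Gamma_+}-\sqrt{\Gamma_-}|\le2$. So $|\Delta|\le2\min_\pm\sqrt{\Gamma_\pm}+2$, and $\Delta^2\preceq8(\Gamma_\theta+I)$. Also
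\[
F_0Y_\theta F_0-Y_\theta=\ket{d_0}\bra{\hat\theta}+\ket{\hat\theta}\bra{d_0},\qquad\|d_0\|=\sqrt2 .
\]
One reflection therefore changes $\bra\chi\Gamma_\theta\ket\chi$ by at most
\[
2\sqrt2\,\|\Delta\chi\|\,\|P_\theta\chi\|\le8\sqrt{1+\bra\chi\Gamma_\theta\ket\chi}\;\|P_\theta\chi\| .
\]
By Cauchy--Schwarz and Eq.~\eqref{eq:orth}, $\omega$ grows by at most $8\sqrt{\omega/M}$. Thus $\sqrt\omega$ grows by at most $4/\sqrt M$, which proves Eq.~\eqref{eq:rare}.

\emph{Step 2: comparing the runs.} Let $L_\theta$ be the product of $1+\gamma\sigma_\theta$ over the filled cells, and let $W_\theta=\min\{\sqrt{L_\theta},2\}$. We claim that for every $\chi$,
\begin{equation}
\|(F_\theta W_\theta-W_\theta F_0)\chi\|\le3\gamma\|P_\theta\chi\|+10\gamma\|\Pi_\theta\chi\| .
\label{eq:hyb}
\end{equation}
The operator is block diagonal in the address and the contents of the other cells. Fix a block, and let $L$ be the product over those other cells.

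If $L(1+\gamma)\le4$, then $W_\theta=\sqrt L\,(I+\gamma Y_\theta)^{1/2}$ on the block. Since $(I+\gamma Y_\theta)^{1/2}\ket{d_0}=\ket{d_\theta}$,
\[
F_\theta W_\theta-W_\theta F_0=\sqrt L\,\ket{d_\theta}\bra{d_0}\big(I-(I+\gamma Y_\theta)\big)=\gamma\sqrt L\,\ket{d_\theta}\bra{\hat\theta}.
\]
As $\sqrt L\,\|d_\theta\|\le2\sqrt2$, these blocks contribute at most the first term of Eq.~\eqref{eq:hyb}.

Otherwise $L>3$, so $L_\theta\ge2$ on the whole block. Then $\gamma S_\theta\ge\ln L_\theta\ge\ln2$, and the block lies in the range of $\Pi_\theta$. On it, $W_\theta$ is within $2\gamma$ of the scalar $\min\{\sqrt L,2\}$. Moreover $\|F_\theta-F_0\|\le2\sqrt2\,\|d_\theta-d_0\|\le2\sqrt2\gamma$. So the block has norm at most $4\gamma+4\sqrt2\gamma\le10\gamma$. This proves Eq.~\eqref{eq:hyb}.

\emph{Step 3: the contradiction.} Let $\chi_i$ be the final state of run $i$. The operator $W_\theta$ fixes the initial state. Summing Eq.~\eqref{eq:hyb} over the $n$ reflections of run $0$, and using Eqs.~\eqref{eq:orth} and~\eqref{eq:rare}, we get
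\[
\avg\|\chi_\theta-W_\theta\chi_0\|\le3\gamma n/\sqrt M+10\gamma nq .
\]
Where $|S_\theta|<2r$, we have $|\ln L_\theta|\le\gamma|S_\theta|+\gamma^2n\le0.03$, and so $|W_\theta-1|\le0.02$. Elsewhere $|W_\theta-1|\le1$. Therefore
\[
\avg\|\chi_\theta-\chi_0\|\le0.02+\frac{3\gamma n}{\sqrt M}+(10\gamma n+1)q
=0.02+O\Big(\gamma+\gamma^2n+\frac{\gamma n+(\gamma n)^2}{\sqrt M}\Big).
\]
By Eq.~\eqref{eq:few}, this is below $0.05$ for small $c_0$. The part of $\chi_\theta$ with output $\theta$ has norm at least $\sqrt{0.66}>0.8$. The same part of $\chi_0$ has average norm at most $M^{-1/2}<0.71$. This is a contradiction, so one of the inequalities in Eq.~\eqref{eq:few} fails.
\end{proof}

\section{Conclusions}
\label{sec:concl}

The simulations of~\cite{AS} indicated that a quantum ensemble benefits from training. We have shown that training can bring it within $\eps$ of its best member on every dataset, and that the necessary and sufficient number of data queries is $\min\{M^{1/4}/\eps,1/\eps^2\}$ up to logarithmic factors. At high precision, selecting a good classifier is therefore polynomially cheaper than estimating all the accuracies. Earlier methods improve on classical sampling for $M$ up to about $\eps^{-2}$. Ours does so up to about $\eps^{-4}$, and beyond that size no method gains more than logarithmic factors.

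These are statements about data access. The fixed unitaries in Lemma~\ref{lem:adv} depend on the descriptions of all the classifiers, and we have not shown that they have small circuits. If each evaluation of a black-box classifier is charged, the $\Omega(\sqrt M/\eps)$ bound of~\cite{WYLC,BKS} still applies. We have not optimized constants or logarithms, and we claim no practical gain at the ensemble sizes simulated in~\cite{AS}.

Two questions remain for future work. One is whether \textsc{Sample} has a gate-efficient implementation. The other is the optimal number of queries for very large ensembles with additional structure, such as a small VC dimension.

\begin{thebibliography}{99}
\bibitem{SP} M. Schuld and F. Petruccione, ``Quantum ensembles of quantum classifiers,'' \emph{Sci. Rep.}, vol. 8, 2772, 2018.
\bibitem{ASP} A. Abbas, M. Schuld, and F. Petruccione, ``On quantum ensembles of quantum classifiers,'' arXiv:2001.10833, 2020.
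\bibitem{AS} I. C. S. Araujo and A. J. da Silva, ``Quantum ensemble of trained classifiers,'' arXiv:2007.09293, 2020.
\bibitem{Mac} A. Macaluso, L. Clissa, S. Lodi, and C. Sartori, ``Quantum ensemble for classification,'' arXiv:2007.01028, 2020.
\bibitem{Tol} E. Tolotti, E. Blanzieri, and D. Pastorello, ``A weighted quantum ensemble of homogeneous quantum classifiers,'' arXiv:2506.07810, 2025.
\bibitem{BHMT} G. Brassard, P. H{\o}yer, M. Mosca, and A. Tapp, ``Quantum amplitude amplification and estimation,'' \emph{Contemp. Math.}, vol. 305, pp. 53--74, 2002.
\bibitem{DH} C. D\"urr and P. H{\o}yer, ``A quantum algorithm for finding the minimum,'' arXiv:quant-ph/9607014, 1996.
\bibitem{WYLC} D. Wang, X. You, T. Li, and A. M. Childs, ``Quantum exploration algorithms for multi-armed bandits,'' in \emph{Proc. AAAI}, 2021.
\bibitem{Bae} E. Bae, ``Query-optimal quantum minimum finding from numerical estimators,'' arXiv:2611.26606, 2026.
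\bibitem{BKS} S. Buchholz, J. M. K\"ubler, and B. Sch\"olkopf, ``Multi-armed bandits and quantum channel oracles,'' arXiv:2301.08544, 2023.
\bibitem{SSG} W. Salmon, S. Strelchuk, and T. Gur, ``Provable advantage in quantum PAC learning,'' in \emph{Proc. COLT}, 2024.
\bibitem{Cha} S. Chatterjee, ``The quantum learning menagerie,'' arXiv:2602.01054, 2026, Open Problem 9.
\bibitem{IYM} N. Isogai, S. Yoshida, and M. Murao, ``Advantage of sample complexity in quantum PAC learning requires inverse access to state-preparation unitaries,'' arXiv:2609.38403, 2026.
\bibitem{Bel} A. Belovs, ``Variations on quantum adversary,'' arXiv:1504.06943, 2015.
\bibitem{BY} A. Belovs and D. Yolcu, ``One-way ticket to Las Vegas and the quantum adversary,'' arXiv:2301.02003, 2023.
\bibitem{Hug} W. J. Huggins, K. Wan, J. McClean, T. E. O'Brien, N. Wiebe, and R. Babbush, ``Nearly optimal quantum algorithm for estimating multiple expectation values,'' \emph{Phys. Rev. Lett.}, vol. 129, 240501, 2022.
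\bibitem{CHJ} A. Cornelissen, Y. Hamoudi, and S. Jerbi, ``Near-optimal quantum algorithms for multivariate mean estimation,'' in \emph{Proc. STOC}, 2022.
\bibitem{GPSTW} S. Grewal, A. Pelecanos, J. Spilecki, E. Tang, and J. Wright, ``Pretty good shadow tomography,'' arXiv:2610.06781, 2026, Theorem 1.1.
\bibitem{Amb} A. Ambainis, ``Quantum walk algorithm for element distinctness,'' \emph{SIAM J. Comput.}, vol. 37, pp. 210--239, 2007.
\bibitem{BB} J.-D. Benamou and Y. Brenier, ``A computational fluid mechanics solution to the Monge--Kantorovich mass transfer problem,'' \emph{Numer. Math.}, vol. 84, pp. 375--393, 2000.
\bibitem{GTC} W. Guo, M. Tao, and Y. Chen, ``Provable benefit of annealed Langevin Monte Carlo for non-log-concave sampling,'' in \emph{Proc. ICLR}, 2025.
\bibitem{CAG} A. Cornelissen, S. Apers, and S. Gribling, ``Improved quantum volume estimation with transducers and amortized quantum walks,'' arXiv:2609.40217, 2026.
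\bibitem{Zha} M. Zhandry, ``How to record quantum queries, and applications to quantum indifferentiability,'' in \emph{Proc. CRYPTO}, 2019.
\bibitem{HM} Y. Hamoudi and F. Magniez, ``Quantum time-space tradeoff for finding multiple collision pairs,'' in \emph{Proc. TQC}, 2021.
\bibitem{BBBV} C. H. Bennett, E. Bernstein, G. Brassard, and U. Vazirani, ``Strengths and weaknesses of quantum computing,'' \emph{SIAM J. Comput.}, vol. 26, pp. 1510--1523, 1997.
\end{thebibliography}

\end{document}
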